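\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\ru}{\mathrm{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Resonant vector bundles, elliptic regularity, and the rigidity of geodesic flows with a $C^2$ Anosov splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed manifold of negative curvature is locally symmetric if the stable and unstable bundles of its geodesic flow are of class $C^2$. For surfaces this is due to Hurder, Katok and Ghys. In higher dimensions it is a long-standing conjecture, and the known proofs require more derivatives. The exponent two is the order of a resonance that the unstable bundle has over a stable manifold in every Hamiltonian system. For a $C^2$ splitting this resonance controls the bundle only in the most contracted directions. We show that these directions, collected from nearby stable manifolds, produce an elliptic system, and we deduce that the splitting is smooth. The method also settles the corresponding question for all contact Anosov flows in dimension five.
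\end{abstract}

\tableofcontents

\section{Introduction}\label{S:intro}

The goal of this paper is to determine the negatively curved manifolds whose horospherical distributions are twice continuously differentiable. The natural setting is the following. Let $M$ be a closed connected manifold of dimension $2n+1$, with a $C^\infty$ contact form $\alpha$ and Reeb field $X$. Assume that the flow $\varphi_t$ of $X$ is Anosov, so that there is an invariant splitting
\begin{equation}\label{E:splitting}
TM=E^\rs\oplus\R X\oplus E^\ru,\qquad \ker\alpha=E^\rs\oplus E^\ru,
\end{equation}
with $E^\rs$ uniformly contracted and $E^\ru$ uniformly expanded. Both bundles are Lagrangian for $\omega=d\alpha$. They are tangent to foliations $W^\rs$ and $W^\ru$ with uniformly smooth leaves, and adding the flow direction gives the weak stable and weak unstable foliations. The normalized volume $\mu$ defined by $\alpha\wedge\omega^n$ is ergodic, and every weak leaf is dense \cite{FH}. We write $0<\lambda_1\le\dots\le\lambda_n$ for the Lyapunov exponents of $\mu$ on $E^\ru$; those on $E^\rs$ are their negatives. The basic example is the geodesic flow of a closed manifold of negative curvature.

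The splitting \eqref{E:splitting} is smooth for locally symmetric spaces, but in general it is only H\"older continuous. Hurder and Katok \cite{HK} proved that when $n=1$ a $C^2$ splitting is $C^\infty$. By a theorem of Ghys \cite{Gh}, a surface with such a splitting therefore has constant curvature. Since that work it has been conjectured that a $C^2$ splitting characterizes locally symmetric spaces in all dimensions; see \cite{Ha02} for a survey. We prove this conjecture.

\begin{theorem}\label{T:geodesic}
Let $\Sigma$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature. If the bundles $E^\rs$ and $E^\ru$ of its geodesic flow are of class $C^2$, then $\Sigma$ is locally symmetric.
\end{theorem}

No pinching is assumed. Theorem \ref{T:geodesic} follows from known results once the splitting is shown to be smooth, and this is the content of our second theorem.

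\begin{theorem}\label{T:contact}
Let $\varphi_t$ be a $C^\infty$ contact Anosov flow for which $E^\rs$ and $E^\ru$ are of class $C^2$. Assume at least one of the following.
\begin{enumerate}
\item[(a)] The flow is orbit equivalent to the geodesic flow of a closed manifold of negative curvature.
\item[(b)] There is no relation $\lambda_i+\lambda_j=\lambda_k$ with $\lambda_k<\lambda_n$.
\end{enumerate}
Then $E^\rs$ and $E^\ru$ are of class $C^\infty$. Consequently, up to finite covers and a smooth time change, $\varphi_t$ is the geodesic flow of a locally symmetric space.
\end{theorem}

Condition (b) holds automatically if $\dim M=5$, and in any dimension if $\lambda_n\le2\lambda_1$. We do not settle the case of contact flows that satisfy neither condition; see Remark \ref{R:general}.

Our starting point is the treatment of resonant vector bundles by Beck, Jaquette and Pieper \cite{BJP}. They study the unstable bundle over the stable manifold of a Hamiltonian equilibrium. The symmetry of the spectrum forces a resonance of order two, so this bundle cannot in general be both regular and invariant. They work with regular frames along the stable manifold, in which the linearized flow is triangular with finitely many resonant terms. A $C^2$ splitting is a situation in which the bundle is invariant and yet is regular at the order of the resonance. Its second derivatives along the stable manifolds then form a continuous invariant tensor $R$, and our task is to show that the bundle is a polynomial, as it would be if only resonant terms were present.

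The analysis of a single stable manifold does not give this. It shows that the second derivative in the most contracted directions is constant, but it allows nonsmooth behavior in the slower directions (\S\ref{S:example}). We therefore use many stable manifolds at once. Unstable holonomy identifies each of them locally with the space $\cX$ of weak unstable plaques, and we first prove that their most contracted directions span $T\cX$. Next we show that, on all these manifolds, $R$ is determined by a single continuous map $\cB$ from $\cX$ to a Grassmannian. Each stable manifold imposes a first-order equation on $\cB$. A single such equation need not be elliptic, but the spanning property implies that finitely many of them together are. Elliptic regularity then carries the bundle past the order of every resonance.

Several ingredients come from earlier work. The tensor $R$ is the curvature of the connection of Kanai \cite{Ka}, and the study of invariant tensors through relations among Lyapunov exponents is due to Feres and Katok \cite{FK}. The spanning property rests on a lemma of Foulon \cite{Fo} in case (a), and on an integration by parts from Benoist, Foulon and Labourie \cite{BFL} in case (b). Holonomy-invariant subbundles are used in a related way by Butler \cite{Bu} and by Gogolev and Rodriguez Hertz \cite{GRH}, and elliptic regularity appears in hyperbolic rigidity already in \cite{LMM}. The new steps are the integrability of the span in \S\ref{S:integrable} and the elliptic system in \S\ref{S:gain}.

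We now describe what was previously known in higher dimensions. For a $C^\infty$ splitting, rigidity was proved under restrictions on the pinching or the dimension in \cite{Ka,FK,Fe}, and in general in \cite{BFL}. The work of Besson, Courtois and Gallot \cite{BCG} turns the resulting conjugacy into an isometry. The argument of \cite{BFL} needs a number of derivatives that grows with the dimension. The bootstrap theorems of Hasselblatt \cite{Ha92} and of Guillarmou and de Poyferr\'e \cite{GdP} start above a threshold that depends on the ratios of the expansion rates, and they do not reach $C^2$ in general. For a geodesic flow with a $C^2$ splitting, Hamenst\"adt \cite{Ham} showed that the Liouville measure has maximal entropy. Together with a theorem of Humbert \cite{Hu}, this gives Theorem \ref{T:geodesic} near real and complex hyperbolic metrics. The obstruction to $C^2$ regularity at a periodic orbit goes back to Anosov; see \cite{HK,Ha94}.

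The paper is organized as follows. In \S\ref{S:background} we describe the unstable bundle over a stable manifold and illustrate the resonance in an example. In \S\ref{S:span} we prove the spanning property. In \S\ref{S:regularity} we show that the bundle is polynomial, and in \S\ref{S:proofs} we complete the proofs of the two theorems.

\section{Background: the unstable bundle over a stable manifold}\label{S:background}

From now on $E^\rs$ and $E^\ru$ are of class $C^2$. By the Frobenius theorem, the strong and weak foliations then have $C^2$ charts. Conditions (a) and (b) are not used in this section.

\subsection{Coordinates and parallel frames}\label{S:frames}

Fix $m_*\in M$, and choose $C^2$ coordinates $x$ on $W^\rs(m_*)$ and $y$ on $W^\ru(m_*)$ that vanish at $m_*$. The flow time $\tau$ completes $y$ to coordinates on the weak unstable plaque of $m_*$. Extend $x$ to be constant on weak unstable plaques, and $(y,\tau)$ to be constant on stable plaques. This gives a $C^2$ chart $(x,y,\tau)\in\cX\times\cY\times I$, with $\cX$ and $\cY$ small balls in $\R^n$, which we call a \emph{box}. In a box,
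\[
X=\partial_\tau,\qquad \alpha=d\tau+p(x,y)\cdot dy,\qquad p(0,y)=0,
\]
where $p$ is $C^1$. The bundles $E^\rs$ and $E^\ru$ have the $C^1$ frames
\[
e_a=\partial_{x_a},\qquad f_j=\partial_{y_j}-p_j\partial_\tau .
\]
Everything below is independent of $\tau$, which we omit. The matrix
\[
g_{aj}=\omega(e_a,f_j)=\partial_{x_a}p_j
\]
is invertible, and it is $C^1$ because $\omega$ is smooth. Thus $p(\cdot,y)$ is a $C^2$ coordinate system on each stable plaque. In the coordinates $(p,y)$, the unstable bundle is the graph $\delta p=U\,\delta y$ of the matrix $U$ defined by
\begin{equation}\label{E:U}
\partial_{y_j}p_l(x,y)=U_{jl}\big(p(x,y),y\big).
\end{equation}
This matrix is symmetric because $E^\ru$ is Lagrangian. The function $p\mapsto U(p,y)$ is the parameterization of the unstable bundle over a stable manifold that we will study.

Following \cite{Ka}, let $\nabla$ be the connection on $E^\rs\oplus E^\ru$ that preserves the two summands and $\omega$, and satisfies
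\[
\nabla_Xw=[X,w],\qquad \nabla_su=\pi^\ru[s,u],\qquad \nabla_us=\pi^\rs[u,s].
\]
Here $s$, $u$ and $w$ are sections of $E^\rs$, $E^\ru$ and $\ker\alpha$, and $\pi^{\rs},\pi^\ru$ are the projections given by \eqref{E:splitting}. The connection is flow invariant, and parallel transport along orbits is $D\varphi_t$. In a $C^2$ frame its coefficients are $C^1$, so its curvature $K$ is continuous. Hence
\[
R(s,s';u,u')=\omega\big(s',K(s,u)u'\big),\qquad s,s'\in E^\rs,\quad u,u'\in E^\ru,
\]
is a continuous, flow-invariant tensor.

Let $f_i^*=\partial/\partial p_i\in E^\rs$ and $e_a^*\in E^\ru$ be the frames that are $\omega$-dual to $f_j$ and $e_a$. Since $[e_a,f_j]=-g_{aj}X$, the \emph{stable frame} $(f^*,f)$ is parallel along weak stable plaques, and the \emph{unstable frame} $(e,e^*)$ is parallel along weak unstable plaques. In particular, $\nabla$ gives each stable leaf a flat affine structure, with affine coordinates $p$. The same is true of unstable leaves. We will always choose $x$ and $y$ to be affine on $W^\rs(m_*)$ and $W^\ru(m_*)$, so that $p(x,0)$ is linear in $x$.

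Denote by $\rho(x,y)$ and $\hat\rho(x,y)$ the arrays of components of $R$ in the stable and unstable frames. They are related by
\begin{equation}\label{E:G}
\hat\rho(x,y)=G(x,y)\rho(x,y),
\end{equation}
where $G(x,y)$ is an invertible linear map that depends smoothly on the matrix $g(x,y)$.

\begin{lemma}\label{L:hessian}
The function $U$ is twice differentiable in $p$, with jointly continuous derivatives, and
\begin{equation}\label{E:hessian}
\rho^{ik}_{jl}:=R(f_i^*,f_k^*;f_j,f_l)=\frac{\partial^2U_{jl}}{\partial p_i\,\partial p_k}.
\end{equation}
Moreover, $K(X,\cdot)=0$, and $K(s,s')=0$ for $s,s'\in E^\rs$.
\end{lemma}

\begin{proof}
Write $\nabla_{f_j}f_l=\sum_k\Gamma_{jl}^kf_k$, with $\Gamma$ continuous. Differentiating $g_{al}=\omega(e_a,f_l)$ along $f_j$ gives
\[
\partial_{x_a}\partial_{y_j}p_l=\partial_{y_j}g_{al}=\sum_k\Gamma^k_{jl}\,\partial_{x_a}p_k ,
\]
so $\partial U_{jl}/\partial p_k=\Gamma_{jl}^k$. The connection matrix of $E^\ru$ in the frame $f$ is $\Theta=\sum_j\Gamma_j\,dy_j$. The formula $K=d\Theta+\Theta\wedge\Theta$ holds in the sense of distributions, as one sees by approximating $f$ in $C^1$ by $C^2$ frames. It gives the last assertion, and also $\partial_{x_a}\Gamma_j=K(e_a,f_j)$. The right-hand side is continuous, so this is a classical derivative, and \eqref{E:hessian} follows.
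\end{proof}

\subsection{Constraints on the second derivatives}\label{S:constraints}

By Lemma \ref{L:hessian}, $R$ is a section of $\cT=\mathrm{Sym}^2(E^{\rs})^*\otimes(E^{\ru})^*\otimes(E^\ru)^*$. The flow acts on $\cT$ by push-forward. For $m\in M$, define
\begin{align*}
\cT^-(m)&=\{T\in\cT_m:\ |\varphi_{t*}T|\to0\text{ as }t\to+\infty\},\\
\cT^+(m)&=\{T\in\cT_m:\ \textstyle\sup_{t\le0}|\varphi_{t*}T|<\infty\},\\
V(m)&=\{v\in E^\rs_m:\ \textstyle\limsup_{t\to+\infty}t^{-1}\log|D\varphi_tv|\le-\lambda_n\}.
\end{align*}
Almost everywhere, $V$ is the fastest Oseledets space in $E^\rs$, and so it is nonzero. Parallel transport $P$ commutes with the flow and is uniformly bounded on paths of bounded length. Therefore $V$ is parallel along weak stable leaves. In a box it is given, in the frame $f^*$, by a subspace $V(y)\subset\R^n$ that does not depend on $x$. For the same reason, and because $R$ is invariant and uniformly continuous,
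\begin{equation}\label{E:transport}
\begin{aligned}
PR(m')-R(m)&\in\cT^-(m)&&\text{if $m'$ is on the weak stable plaque of $m$},\\
PR(m')&\in\cT^+(m)&&\text{if $m'$ is on the weak unstable plaque of $m$}.
\end{aligned}
\end{equation}

\begin{lemma}\label{L:weights}
For almost every $m$ we have $\cT^-(m)\cap\cT^+(m)=\{0\}$, and
\begin{equation}\label{E:fast}
T(v,v;\cdot,\cdot)=0\qquad\text{for all }T\in\cT^-(m),\ v\in V(m).
\end{equation}
\end{lemma}

\begin{proof}
We first show that the decay in $\cT^-$ is exponential; compare \cite{BP}. The spaces $\cT^-(m)$ are measurable and invariant, and $\|\varphi_{t*}|_{\cT^-(m)}\|\to0$. Choose $t_0>0$ and a set $S$ of positive measure on which this norm is at most $1/2$ for all $t\ge t_0$. By ergodicity, almost every orbit visits $S$ at positive times $t_1<t_2<\cdots$ with $t_{k+1}-t_k\ge t_0$ and $t_k=O(k)$. The norm at time $t_k$ is then $O(2^{-k})$. Hence $\cT^-(m)$ lies in the sum of the Oseledets spaces of $\cT$ with negative exponents. A nonzero element of this sum is unbounded in backward time, which proves the first claim. For the second, there is $c>0$ such that
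\[
|T(v,v;u,u')|\le|\varphi_{t*}T|\,|D\varphi_tv|^2\,|D\varphi_tu|\,|D\varphi_tu'|\le e^{-ct-2\lambda_nt+2\lambda_nt+o(t)},
\]
and we let $t\to+\infty$.
\end{proof}

We call a point \emph{typical} if the conclusions of Lemma \ref{L:weights} hold there. The cancellation of the two terms $2\lambda_nt$ in the last estimate is the resonance of order two.

\subsection{Example with a resonance: a Hamiltonian saddle}\label{S:example}

The following computation is not needed for the proofs, but it shows what remains to be done. Consider the Hamiltonian system $\dot p=-(1+bpy)p$, $\dot y=(1+bpy)y$. On the stable manifold $y=0$, the variational equation has the matrix
\[
\begin{pmatrix}-1&-bp^2\\0&1\end{pmatrix}.
\]
For $b=12$ this is the normal form found in \cite[\S2.4]{BJP}. The line field $\delta p=U(p)\,\delta y$ is invariant when $pU'-2U=bp^2$, that is, when $U=bp^2\log|p|+cp^2$ on each half-line. If $U$ is $C^2$, then $b=0$ and $U$ is a polynomial. The free coefficient $c$ corresponds to $R$.

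Now take the linear saddle $\dot p=-\Lambda p$, $\dot y=\Lambda y$, where $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$. Invariance means
\[
U_{jl}(e^{-\Lambda t}p)=e^{-(\lambda_j+\lambda_l)t}U_{jl}(p).
\]
If $U$ is $C^2$, then differentiating twice and letting $t\to\infty$ shows that $\partial_{p_n}^2U$ is constant, in agreement with \eqref{E:fast}. However, when $\lambda_1<\lambda_n$, the entry $U_{nn}=|p_1|^{2\lambda_n/\lambda_1}$ is invariant and $C^2$, and it is usually not smooth. Such terms cannot be excluded by looking at one stable manifold.

\section{Proving that the fastest directions span the stable bundle}\label{S:span}

In a box, each $v\in V(y)$ defines a $C^1$ vector field on $\cX$,
\[
Z_{y,v}(x)=\big(\partial_xp(x,y)\big)^{-1}v ,
\]
which is constant in the coordinates $p(\cdot,y)$. The aim of this section is the following result.

\begin{proposition}\label{P:span}
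Assume (a) or (b). Let $x\in\cX$, let $0\ne\ell\in T_x^*\cX$, and let $\cY'\subset\cY$ be open and nonempty. Then, for $y$ in a subset of $\cY'$ of positive measure, there is $v\in V(y)$ with $\ell(Z_{y,v}(x))\neq0$.
\end{proposition}

\subsection{Integrability of the span}\label{S:integrable}

For $r>0$, let $N_r(m)$ be the space of $\ell\in(E^\rs_m)^*$ whose parallel extension along $W^\ru(m)$ annihilates $V$ at almost every point of the open $r$-ball about $m$ in that leaf. Set $N=\bigcap_rN_r$, and let $F\subset E^\rs$ be the annihilator of $N$.

\begin{lemma}\label{L:F}
We have $N_r=N$ for every $r>0$. Moreover, $F$ is a nonzero invariant $C^1$ subbundle that is parallel along weak unstable leaves and contains $V$ almost everywhere. In each box, the distribution that it defines on $\cX$ is integrable.
\end{lemma}

\begin{proof}
The holonomy of the weak stable foliation between nearby unstable leaves preserves null sets, and $V$ is parallel along weak stable leaves. It follows that each $N_r$ is a closed subset of $(E^\rs)^*$, and so is $N$. Thus $\dim N_r$ and $\dim N$ are upper semicontinuous. The family $N$ is flow invariant and parallel along unstable leaves, so $\dim N$ is constant on each weak unstable leaf. These leaves are all dense. Hence $\dim N$ is constant, and $N$ is a continuous subbundle.

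The compact sets $\{\dim N_r>\dim N\}$ decrease with $r$ and have empty intersection, so $N_{r_0}=N$ for some $r_0$. Given $r>0$, for large $t$ the map $\varphi_t$ takes each unstable $r$-ball onto a set containing an $r_0$-ball. It therefore takes $N_r$ into $N_{r_0}=N$. This proves that $N_r=N$.

In a box, $F$ is given in the frame $e$ by a continuous distribution $F(x)$ on $\cX$. By Fubini's theorem and continuity, for almost every $y$ all the fields $Z_{y,v}$ are everywhere tangent to $F$. Since $N_r=N$, these fields span $F(x)$ at each $x$, even after a null set of $y$ is discarded. Hence $F$ is nonzero and of class $C^1$.

We may now define the continuous invariant tensor
\begin{equation}\label{E:A}
A:E^\rs\otimes F\to E^\rs/F,\qquad A(s,w)=\nabla_sw \bmod F .
\end{equation}
For almost every $m$, and for $v\in V(m)$ and $w\in F(m)$, invariance gives
\[
|A(v,w)|\le C\,\|(D\varphi_t|_{E^\rs_m})^{-1}\|\,|D\varphi_tv|\,|D\varphi_tw|\le e^{o(t)}|D\varphi_tw|\longrightarrow0 .
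\]
On the stable plaque labeled by $y$, the field $Z=Z_{y,v}$ is constant in affine coordinates, so $[Z,w]=\nabla_Zw$ for every $C^1$ section $w$ of $F$. Thus, for almost every $y$, the bracket $[Z,w]$ is tangent to $F$ at almost every $x$, and by continuity at every $x$. Since such fields $Z$ span $F$, the Frobenius theorem applies.
\end{proof}

Because $N_r=N$, Proposition \ref{P:span} will follow once we show that $F=E^\rs$.

\subsection{Exclusion of a proper subbundle}

For case (a) we use the following lemma of Foulon, whose short proof we include.

\begin{lemma}[\cite{Fo}]\label{L:foulon}
Let $\gamma$ be a homeomorphism of $S^n$ with distinct fixed points $a$ and $b$, such that $\gamma^k\to a$ locally uniformly on $S^n\setminus\{b\}$ as $k\to\infty$. Then $\gamma$ preserves no topological foliation of dimension $d$ with $0<d<n$.
\end{lemma}

\begin{proof}
Suppose that it does, and consider the leaves of the restriction of the foliation to $S^n\setminus\{b\}$. Let $O\not\ni b$ be a foliation chart at $a$. There is a neighborhood $O'$ of $a$ in which two points lie on the same plaque of $O$ if and only if their images under $\gamma$ do. Choose an open neighborhood $O''$ of $a$ with $\gamma^kO''\subset O'$ for all $k\ge0$.

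A leafwise path joining two points of $O''$ is mapped into $O$ by a high power of $\gamma$. The images of its endpoints then lie on one plaque of $O$, and hence so do the endpoints. Thus each leaf meets $O''$ in at most one plaque. In particular there are infinitely many leaves. Since the sets $\gamma^{-k}O''$ cover $S^n\setminus\{b\}$, each leaf is closed in $S^n\setminus\{b\}$.

No leaf is compact, since a power of $\gamma$ would map it into $O$. So every leaf accumulates at $b$. In a foliation chart at $b$, let $Q$ be the plaque of $b$. Each leaf either meets $Q\setminus\{b\}$ or contains plaques converging to $Q$, and in the second case it again meets $Q\setminus\{b\}$ because it is closed. But $Q\setminus\{b\}$ has at most two components, so there are at most two leaves. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:span}]
Suppose that $F\ne E^\rs$.

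In case (a), let $\Sigma$ be the negatively curved manifold, and pass to the cover of $M$ that corresponds to the unit tangent bundle of $\widetilde\Sigma$. An orbit equivalence preserves weak leaves. The space of weak unstable leaves of this cover is therefore the sphere at infinity $S^n$, and the coordinates $x$ of the boxes are charts on it. By Lemma \ref{L:F}, the bundle $F$ defines a $\pi_1(\Sigma)$-invariant foliation of $S^n$ of dimension strictly between $0$ and $n$. Any nontrivial element of $\pi_1(\Sigma)$ then contradicts Lemma \ref{L:foulon}.

In case (b), the bounded invariant tensor \eqref{E:A} sends a pair of Oseledets vectors with exponents $-\lambda_i$ and $-\lambda_j$ into the Oseledets space of $E^\rs/F$ with exponent $-\lambda_i-\lambda_j$. Since $V\subset F$, every exponent of $E^\rs/F$ has the form $-\lambda_k$ with $\lambda_k<\lambda_n$. Hence $A=0$, and $F$ is parallel in all directions. So is $N\neq0$, which we regard as a subbundle of $E^\ru$ by means of $\omega$. A parallel subbundle for a $C^1$ connection is $C^2$.

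We now argue as in \cite{BFL}. Choose a positive $C^2$ density $\nu$ on the fibers of $N$, and write $\nabla\nu=\theta\otimes\nu$. The form $\theta$ is $C^1$, and $\Omega=d\theta$ equals $\mathrm{tr}(K|_N)$ up to sign. Thus $\Omega$ is continuous and invariant, and $\Omega(X,\cdot)=0$. By ergodicity there are constants $c_k$ with $\Omega^k\wedge\omega^{n-k}=c_k\,\omega^n$. The number $c=\int\theta(X)\,d\mu$ is, up to sign, the sum of the Lyapunov exponents on $N$, so $c\ne0$. Stokes' theorem applied to $\theta\wedge\alpha\wedge\Omega^k\wedge\omega^{n-k-1}$ gives $c_{k+1}=c\,c_k$. Hence $c_n=c^n\ne0$, and $\Omega$ is nondegenerate on $\ker\alpha$.

On the other hand, let $w\in F$ and $\ell\in N$. The tensor $R$ is symmetric in its first two arguments, and $K$ preserves $N$. Therefore, for $s\in E^\rs$ and $u\in E^\ru$,
\[
\omega\big(s,K(w,u)\ell\big)=\omega\big(w,K(s,u)\ell\big)=0 .
\]
Together with the last assertion of Lemma \ref{L:hessian}, this shows that $\Omega(w,\cdot)=0$. Since $F\neq0$, we have a contradiction.
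\end{proof}

\section{Regularity of the unstable bundle over the stable manifolds}\label{S:regularity}

We assume (a) or (b) for the rest of the paper. In this section we show that $U$ is a polynomial in $p$. We write $\N=\{0,1,\dots\}$, and $C^r$ denotes a H\"older space when $r\notin\N$.

\subsection{Analytic framework}

We need a regularity result for solutions that are only known to be continuous. For $r\in\{0\}\cup(\frac12+\N)$, set $r'=\frac12$ if $r=0$ and $r'=r+1$ otherwise.

\begin{lemma}\label{L:elliptic}
Let $c$ and $z$ be vector-valued functions near $x_0\in\R^n$, with $c$ of class $C^{r+1}$ and $z$ continuous. Suppose that
\[
\sum_{a=1}^n\partial_{a}\big[\cG_a(c(x),z(x))\big]=0
\]
in the sense of distributions, where the vector-valued functions $\cG_a$ are smooth. Put $L_a=\partial_z\cG_a(c(x_0),z(x_0))$, and assume that $\sum_a\ell_aL_a$ is injective for every $\ell\in\R^n\setminus\{0\}$. Then $z$ is of class $C^{r'}$ near $x_0$.
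\end{lemma}

\begin{proof}
Let $L=\sum_aL_a\partial_a$ and $q=2n$. By the Mikhlin multiplier theorem,
\begin{equation}\label{E:mikhlin}
\|u\|_{L^q}\le C\big(\|Lu\|_{W^{-1,q}}+\|u\|_{W^{-1,q}}\big),\qquad u\in L^q(\R^n).
\end{equation}
Write $H_a=\cG_a(c,z)$, and let $D_h$ be a difference quotient with small step $h$. By the mean value theorem,
\[
D_hH_a=(L_a+\varepsilon_a^h)D_hz+b_a^h .
\]
Here $b_a^h$ is bounded uniformly in $h$, and $\varepsilon_a^h$ is as small as we wish on a small enough ball about $x_0$. Let $\chi$ be a smooth cutoff supported in that ball and equal to one near $x_0$, and set $u=\chi D_hz$. The equation gives
\[
Lu=\sum_a\Big[(\partial_a\chi)D_hH_a-\partial_a(\varepsilon_a^hu)-\partial_a(\chi b_a^h)\Big].
\]
Difference quotients of bounded functions are locally bounded in $W^{-1,q}$. Hence \eqref{E:mikhlin} yields $\|u\|_{L^q}\le C'+\frac12\|u\|_{L^q}$, with $C'$ independent of $h$. It follows that $z\in W^{1,2n}\subset C^{1/2}$ near $x_0$.

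Now let $r>0$. By the chain rule, $\sum_a\tilde L_a\partial_az=b$, where $\tilde L_a=\partial_z\cG_a(c,z)$ and $b=-\sum_a\partial_c\cG_a(c,z)\,\partial_ac$. Therefore
\[
\sum_{a,k}\partial_k\big(L_k^T\tilde L_a\,\partial_az\big)=\sum_k\partial_k(L_k^Tb).
\]
This system satisfies the Legendre--Hadamard condition near $x_0$. If $z\in C^\sigma$ with $\sigma\in\frac12+\N$ and $\sigma\le r$, then $\tilde L_a$ and $b$ are $C^\sigma$. The interior Schauder theory for systems in divergence form \cite[Ch.~5]{GM} then gives $z\in C^{\sigma+1}$, and the result follows by induction.
\end{proof}

\subsection{Construction of the elliptic system}\label{S:gain}

Let $(\mathrm H_r)$ be the following statement: on some nonempty open subset of $M$, the restrictions of $R$ to the stable plaques are uniformly bounded in $C^r$, when written in affine coordinates and parallel frames. Since $R$ is continuous, $(\mathrm H_0)$ holds.

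\begin{proposition}\label{P:gain}
For $r\in\{0\}\cup(\frac12+\N)$, the statement $(\mathrm H_r)$ implies $(\mathrm H_{r'})$.
\end{proposition}

\begin{proof}
Take a small box inside the open set given by $(\mathrm H_r)$. By \eqref{E:hessian}, the functions $U(\cdot,y)$ are uniformly bounded in $C^{r+2}$. Along the segment from $0$ to $y$, \eqref{E:U} is an ordinary differential equation for $p$ whose initial value is linear in $x$. After shrinking the box, we conclude that
\begin{equation}\label{E:coeff}
p(\cdot,y)\text{ is bounded in }C^{r+2}\text{ and }g(\cdot,y)\text{ is bounded in }C^{r+1},\text{ uniformly in }y.
\end{equation}

\emph{Step 1: reduction to one unknown function of $x$.} With the box now fixed, define
\[
\cA(y)=\text{affine span of }\{\rho(x,y):x\in\cX\},\qquad
\cB(x)=\text{linear span of }\{\hat\rho(x,y):y\in\cY\}.
\]
The sets $\cX_1\subset\cX$ and $\cY_1\subset\cY$ on which $\dim\cB$ and $\dim\cA$ are maximal are open and nonempty, and $\cB$ and $\cA$ are continuous on them. Choose $x_0\in\cX_1$ so that $(x_0,y)$ is typical for almost every $y$, and put $z_0=\cB(x_0)$. We will show that $\cB$, as a map into a Grassmannian, is $C^{r'}$ near $x_0$.

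Let $m=(x_0,y)$ be typical. By \eqref{E:transport}, the direction space of $\cA(y)$ represents a subspace of $\cT^-(m)$ in the stable frame, and $z_0$ represents a subspace of $\cT^+(m)$ in the unstable frame. By Lemma \ref{L:weights}, these subspaces meet trivially. We can therefore enlarge $\cA(y)$ to an affine space $\tilde\cA(y)$ whose direction is complementary to $G(x_0,y)^{-1}z_0$. This enlargement is not required to be invariant. For $(x,z)$ near $(x_0,z_0)$, define $\Phi_y(x,z)$ by
\begin{equation}\label{E:Phi}
\tilde\cA(y)\cap G(x,y)^{-1}z=\{\Phi_y(x,z)\}.
\end{equation}
Then $\Phi_y$ is a smooth function of $g(x,y)$ and $z$. By \eqref{E:G} and the definitions of $\cA$ and $\cB$,
\begin{equation}\label{E:reduction}
\rho(x,y)=\Phi_y(x,\cB(x))\qquad\text{for $x$ near $x_0$}.
\end{equation}
A tangent vector $\zeta$ to the Grassmannian at $z_0$ is a linear map from $z_0$ to the quotient of the space of arrays by $z_0$. Differentiating the relation $G\Phi_y(x_0,z)\in z$ gives
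\begin{equation}\label{E:zeta}
G(x_0,y)\,\partial_z\Phi_y(x_0,z_0)\zeta\equiv\zeta\big(\hat\rho(x_0,y)\big)\pmod{z_0}.
\end{equation}

\emph{Step 2: the equations from one stable manifold.} Keep $y$ as above and let $v\in V(y)$. With $d$ denoting the exterior derivative in $x$, we have, for all $i,j,l$,
\begin{equation}\label{E:system}
d\Big(\sum_k\rho^{ik}_{jl}(x,y)\,dp_k(x,y)\Big)=0,\qquad
d\Big(\sum_{i,k}\rho^{ik}_{jl}(x,y)\,v_iv_k\Big)=0
\end{equation}
in the sense of distributions. The first equation holds by \eqref{E:hessian}. The second holds by \eqref{E:transport} and \eqref{E:fast}, which show that the function being differentiated is constant. Substitute \eqref{E:reduction} into \eqref{E:system} and use a chart of the Grassmannian. The result is a system for $z=\cB(x)$ of the form in Lemma \ref{L:elliptic}, with $c=g(\cdot,y)$.

Suppose that its symbol at $x_0$ and at a covector $\ell\ne0$ annihilates $\zeta$. Write $\ell=\sum_k\ell^kdp_k$ and $\eta=\partial_z\Phi_y(x_0,z_0)\zeta$. The first equation gives $\ell\wedge\sum_k\eta_{jl}^{ik}dp_k=0$. Since $\eta$ is symmetric in $i$ and $k$, this means that
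\[
\eta^{ik}_{jl}=\ell^i\ell^k\,q_{jl}
\]
for some matrix $q$. The second equation then gives $\ell(Z_{y,v}(x_0))^2\,q=0$. In view of \eqref{E:zeta}, we have shown that
\begin{equation}\label{E:alternative}
\ell\big(Z_{y,v}(x_0)\big)=0\qquad\text{or}\qquad\zeta\big(\hat\rho(x_0,y)\big)=0 .
\end{equation}

\emph{Step 3: ellipticity.} Let $\ell\neq0$ and $\zeta\ne0$. The vectors $\hat\rho(x_0,y)$ span $z_0$, so $\zeta(\hat\rho(x_0,y))\neq0$ for $y$ in a nonempty open set. By Proposition \ref{P:span}, this set contains a $y$ for which $(x_0,y)$ is typical and \eqref{E:alternative} fails for some $v\in V(y)$. The failure of \eqref{E:alternative} is an open condition on $(\ell,\zeta)$. By compactness of the set $\{|\ell|=|\zeta|=1\}$, there are finitely many pairs $(y,v)$ whose systems \eqref{E:system}, taken together, have injective symbol at $x_0$. Lemma \ref{L:elliptic} and \eqref{E:coeff} now show that $\cB$ is $C^{r'}$ near $x_0$.

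\emph{Step 4: uniformity in $y$.} Choose $y_0\in\cY_1$ with $(x_0,y_0)$ typical. Write $\tilde\cA(y_0)=\cA(y_0)+S$, where the linear space $S$ meets the direction of $\cA(y_0)$ trivially. For all $y$ near $y_0$, typical or not, use $\cA(y)+S$ in place of $\tilde\cA(y)$. This space is continuous in $y$, and transversality is an open condition. Hence \eqref{E:Phi} and \eqref{E:reduction} hold on a full neighborhood of $(x_0,y_0)$. By \eqref{E:coeff} and Step 3, the functions $\rho(\cdot,y)$ are uniformly bounded in $C^{r'}$ there, both as functions of $x$ and as functions of $p$.
\end{proof}

\subsection{The polynomial form of the bundle}

We can now pass the order of all resonances.

\begin{proposition}\label{P:poly}
In every box, $U(p,y)$ is a polynomial in $p$ of bounded degree, with coefficients that are continuous in $y$. Consequently, $p(x,y)$ is $C^\infty$ in $x$, and each of its $x$-derivatives is locally bounded uniformly in $y$.
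\end{proposition}

\begin{proof}
Choose an integer $k$ so large that $\|D\varphi_t|_{E^\rs}\|^{k+2}\|D\varphi_t|_{E^\ru}\|^2\to0$ uniformly as $t\to+\infty$. By Proposition \ref{P:gain}, there is a nonempty open set $O$ on which the $k$th covariant derivative $D^kR$ along stable leaves exists and is bounded.

Let $m$ have a dense forward orbit. There are times $t_j\to\infty$ such that $\varphi_{t_j}$ eventually maps any given compact subset of $W^\rs(m)$ into $O$. The flow is affine on stable leaves and preserves $R$. Hence $D^kR$ exists on $W^\rs(m)$ and satisfies
\[
|D^kR|\le C\,\|D\varphi_{t_j}|_{E^\rs}\|^{k+2}\,\|D\varphi_{t_j}|_{E^\ru}\|^2\longrightarrow0 .
\]
So in any box, $U(\cdot,y)$ is a polynomial of degree at most $k+1$ for a dense set of $y$. By continuity this is true for all $y$, with continuous coefficients. The last assertion follows from the differential equation \eqref{E:U}.
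\end{proof}

\section{Smoothness of the splitting and proofs of the main results}\label{S:proofs}

Proposition \ref{P:poly} gives smoothness in the affine coordinates, which are not yet known to be smooth functions on $M$. We deal with this in two stages, using the following published results.

\begin{theorem}[\cite{Gh,BFL,BCG}]\label{T:BFL}
A $C^\infty$ contact Anosov flow on a closed connected manifold with $C^\infty$ bundles $E^\rs$ and $E^\ru$ is, up to finite covers and a $C^\infty$ time change, smoothly conjugate to the geodesic flow of a compact locally symmetric space of negative curvature. If it is itself the geodesic flow of a negatively curved metric, then that metric is locally symmetric.
\end{theorem}

\begin{lemma}[\cite{Jo}]\label{L:journe}
Consider two continuous, transverse foliations of complementary dimensions with uniformly $C^\infty$ leaves. A function that is uniformly $C^\infty$ along the leaves of both is $C^\infty$.
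\end{lemma}

\subsection{An auxiliary smooth structure}

\begin{lemma}\label{L:atlas}
The boxes form a $C^\infty$ atlas on $M$, which is $C^2$-compatible with the original one. In this atlas $\alpha$, $X$, $E^\rs$ and $E^\ru$ are $C^\infty$.
\end{lemma}

\begin{proof}
Since $U$ is symmetric, $p=\partial_y\Delta$ for a function $\Delta$ with $\Delta(x,0)=0$. As $p(0,y)=0$, we also have $\Delta(0,y)=0$. By Proposition \ref{P:poly}, all $x$-derivatives of $\Delta$ are locally bounded.

The function $\tau+\Delta$ is constant on unstable plaques, and
\[
-\alpha=-d(\tau+\Delta)+\partial_x\Delta\cdot dx .
\]
Thus $(y,x,-\tau-\Delta)$ is a box for the reversed flow, in which $\partial_x\Delta$ plays the role of $p$. Conditions (a) and (b) are preserved by time reversal. Hence all $y$-derivatives of $\partial_x\Delta$, and therefore of $\Delta$, are locally bounded. It follows that $\sum_a(\partial_{x_a}^{2k}+\partial_{y_a}^{2k})\Delta$ is locally bounded for every $k$. These operators are elliptic, so $\Delta$ is $C^\infty$ in $(x,y)$. Hence $\alpha$, $X$ and the two bundles are $C^\infty$ in each box.

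Let $(\tilde x,\tilde y,\tilde\tau)$ be an overlapping box. Locally $\tilde x$ depends only on $x$, and on a common stable plaque the affine coordinates $p$ and $\tilde p$ differ by an affine map. So $\tilde x$ is a smooth function of $x$. In the same way, $\tilde y$ is a smooth function of $y$. Finally, $d\tilde\tau=d\tau+p\cdot dy-\tilde p\cdot d\tilde y$ is smooth.
\end{proof}

Apply Theorem \ref{T:BFL} in this atlas. On a locally symmetric space, normalized to have maximal curvature $-1$, the contraction rates of the geodesic flow lie between $1$ and $2$. A time change only reparameterizes the action on $(E^\rs\oplus\R X)/\R X$. We conclude that there is an additive cocycle $\sigma$, with $C^{-1}t\le\sigma(m,t)\le Ct$, such that
\begin{equation}\label{E:pinch}
\|D\varphi_t|_{E^\rs_m}\|\le Ce^{-\sigma(m,t)},\qquad\|(D\varphi_t|_{E^\rs_m})^{-1}\|\le Ce^{2\sigma(m,t)},\qquad t\ge0 .
\end{equation}
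These bounds also hold in the original smooth structure, since the two atlases are $C^1$-compatible.

\subsection{Return to the original smooth structure}

By \eqref{E:pinch}, the stable manifolds themselves have no resonances of order greater than two. This allows us to use the classical argument of Sternberg \cite{St}.

\begin{lemma}\label{L:sternberg}
The affine coordinates on stable plaques are uniformly $C^\infty$ in the original smooth structure.
\end{lemma}

\begin{proof}
Fix $m\in M$ and a large time $T$. Put $m_k=\varphi_{kT}(m)$ and $\sigma_k=\sigma(m,kT)$. In exponential charts of a fixed small radius on the leaves $W^\rs(m_k)$, the map $\varphi_T$ becomes a sequence of uniformly $C^\infty$ contractions $\psi_k$ that fix $0$. Set $\Psi_k=\psi_{k-1}\circ\dots\circ\psi_0$. We claim that, for every $r\in\N$,
\begin{equation}\label{E:Psi}
\|\Psi_k\|_{C^r}\le C_re^{-\sigma_k}.
\end{equation}
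By \eqref{E:pinch} and parallel transport along plaques, the derivative of $\psi_{k-1}\circ\dots\circ\psi_j$ is $O(e^{\sigma_j-\sigma_k})$ on the whole chart. This gives the claim for $r\le1$. For $r\geq2$, we have $D^r\Psi_{j+1}=D\psi_j\,D^r\Psi_j$ plus terms that are at least quadratic in lower derivatives of $\Psi_j$. By induction on $r$, we obtain $\|D^r\Psi_k\|\le C\sum_{j<k}e^{\sigma_j-\sigma_k}e^{-2\sigma_j}$, which proves \eqref{E:Psi}.

Let $h_k$ be the affine coordinate at $m_k$ with $h_k(0)=0$ and $Dh_k(0)=I$. Then
\begin{equation}\label{E:conj}
h_{k+1}\circ\psi_k=D\psi_k(0)\,h_k .
\end{equation}
The equation $\nabla dh_k=0$ has uniformly $C^1$ coefficients, so the $h_k$ are uniformly $C^3$. Let $Q_k$ be the quadratic Taylor polynomial of $h_k$, and define
\[
h^{(k)}=D\Psi_k(0)^{-1}\,Q_k\circ\Psi_k .
\]
By \eqref{E:pinch}, \eqref{E:Psi} and \eqref{E:conj}, we have $|h_0-h^{(k)}|\le Ce^{2\sigma_k}e^{-3\sigma_k}\to0$. Moreover,
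\[
h^{(k+1)}-h^{(k)}=D\Psi_{k+1}(0)^{-1}\big(Q_{k+1}\circ\psi_k-D\psi_k(0)Q_k\big)\circ\Psi_k .
\]
The map in parentheses is uniformly $C^\infty$, and by \eqref{E:conj} its $2$-jet at $0$ vanishes. Hence $\|h^{(k+1)}-h^{(k)}\|_{C^r}\le C_re^{-\sigma_k}$ for every $r$. These bounds are summable and the constants do not depend on $m$, so $h_0$ is uniformly $C^\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:geodesic} and \ref{T:contact}]
In a box, the coordinate $x$ is constant on weak unstable plaques. On stable plaques it is a uniformly smooth function of the affine coordinates $p$, by Proposition \ref{P:poly}. By Lemmas \ref{L:sternberg} and \ref{L:journe}, the submersion $x$ is therefore $C^\infty$ in the original smooth structure. Hence $E^\ru=\ker dx\cap\ker\alpha$ is $C^\infty$. Reversing time, so is $E^\rs$. Theorem \ref{T:contact} now follows from the first part of Theorem \ref{T:BFL}. The geodesic flow of $\Sigma$ satisfies (a), so Theorem \ref{T:geodesic} follows from the second part.
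\end{proof}

\begin{remark}\label{R:general}
Conditions (a) and (b) were used only to show that $F=E^\rs$ for the flow and for its reversal. Thus, for an arbitrary $C^\infty$ contact Anosov flow with a $C^2$ splitting, we have proved the following alternative. Either the splitting is $C^\infty$, or there is an invariant $C^1$ foliation of positive codimension whose leaves strictly contain those of one of the two weak foliations. We do not know whether the second case can occur.
\end{remark}

\begin{thebibliography}{GRH24}

\bibitem[BJP25]{BJP} M. Beck, J. Jaquette, and H. Pieper. Resonant vector bundles, conjugate points, and the stability of pulse solutions to the Swift--Hohenberg equation using validated numerics: Part I. arXiv:2510.24417, 2025.

\bibitem[BFL92]{BFL} Y. Benoist, P. Foulon, and F. Labourie. Flots d'Anosov \`a distributions stable et instable diff\'erentiables. \emph{J. Amer. Math. Soc.}, 5:33--74, 1992.

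\bibitem[BCG95]{BCG} G. Besson, G. Courtois, and S. Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem[BP92]{BP} P. Bougerol and N. Picard. Strict stationarity of generalized autoregressive processes. \emph{Ann. Probab.}, 20:1714--1730, 1992.

\bibitem[But18]{Bu} C. Butler. Rigidity of equality of Lyapunov exponents for geodesic flows. \emph{J. Differential Geom.}, 109:39--79, 2018.

\bibitem[Fer91]{Fe} R. Feres. Geodesic flows on manifolds of negative curvature with smooth horospheric foliations. \emph{Ergodic Theory Dynam. Systems}, 11:653--686, 1991.

\bibitem[FK89]{FK} R. Feres and A. Katok. Invariant tensor fields of dynamical systems with pinched Lyapunov exponents and rigidity of geodesic flows. \emph{Ergodic Theory Dynam. Systems}, 9:427--432, 1989.

\bibitem[FH19]{FH} T. Fisher and B. Hasselblatt. \emph{Hyperbolic Flows}. European Mathematical Society, 2019.

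\bibitem[Fou94]{Fo} P. Foulon. Feuilletages des sph\`eres et dynamiques Nord-Sud. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 318:1041--1042, 1994.

\bibitem[Ghy87]{Gh} \'E. Ghys. Flots d'Anosov dont les feuilletages stables sont diff\'erentiables. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 20:251--270, 1987.

\bibitem[GM12]{GM} M. Giaquinta and L. Martinazzi. \emph{An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs}. Edizioni della Normale, second edition, 2012.

\bibitem[GRH24]{GRH} A. Gogolev and F. Rodriguez Hertz. Smooth rigidity for higher-dimensional contact Anosov flows. \emph{Ukrainian Math. J.}, 75, 2024.

\bibitem[GdP22]{GdP} C. Guillarmou and T. de Poyferr\'e. A paradifferential approach for hyperbolic dynamical systems and applications. With an appendix by Y. Guedes Bonthonneau. \emph{Tunisian J. Math.}, 4, 2022.

\bibitem[Ham95]{Ham} U. Hamenst\"adt. Invariant two-forms for geodesic flows. \emph{Math. Ann.}, 301:677--698, 1995.

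\bibitem[Has92]{Ha92} B. Hasselblatt. Bootstrapping regularity of the Anosov splitting. \emph{Proc. Amer. Math. Soc.}, 115:817--819, 1992.

\bibitem[Has94]{Ha94} B. Hasselblatt. Regularity of the Anosov splitting and of horospheric foliations. \emph{Ergodic Theory Dynam. Systems}, 14:645--666, 1994.

\bibitem[Has02]{Ha02} B. Hasselblatt. Hyperbolic dynamical systems. In \emph{Handbook of Dynamical Systems}, Vol. 1A, pages 239--319. North-Holland, 2002.

\bibitem[Hum24]{Hu} T. Humbert. Katok's entropy conjecture near real and complex hyperbolic metrics. Preprint, 2024.

\bibitem[HK90]{HK} S. Hurder and A. Katok. Differentiability, rigidity and Godbillon--Vey classes for Anosov flows. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 72:5--61, 1990.

\bibitem[Jou88]{Jo} J.-L. Journ\'e. A regularity lemma for functions of several variables. \emph{Rev. Mat. Iberoamericana}, 4:187--193, 1988.

\bibitem[Kan88]{Ka} M. Kanai. Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations. \emph{Ergodic Theory Dynam. Systems}, 8:215--239, 1988.

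\bibitem[LMM86]{LMM} R. de la Llave, J. M. Marco, and R. Moriy\'on. Canonical perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic cohomology equation. \emph{Ann. of Math.}, 123:537--611, 1986.

\bibitem[Ste57]{St} S. Sternberg. Local contractions and a theorem of Poincar\'e. \emph{Amer. J. Math.}, 79:809--824, 1957.

\end{thebibliography}

\end{document}
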